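# Ill-posedness and justification of the Zakharov equation for deep water waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Zakharov equation, the standard deterministic model for four-wave interactions of deep water gravity waves, in two horizontal dimensions. With the usual kernel of Krasitskii the equation is ill-posed: generic data in $H^s$, $s>3$, have no $H^s$ solution on any time interval. The instability comes from quartets far from resonance, and discarding them gives a well-posed Hamiltonian equation. We prove that this equation, as well as suitable Galerkin truncations of the original one, approximates three-dimensional water waves of steepness $\epsilon$ with error $O(\epsilon^2)$ for times of order $\epsilon^{-2}$. The data are analytic and may be localized, periodic or almost periodic. No assumption is made on the shape of their spectrum, and the constants do not depend on the periods. The existence of such water waves on this time scale is part of the result.

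## 1. Introduction

### 1.1. Motivation

Gravity waves on deep water have no resonant triads. Waves of steepness $\epsilon$ therefore exchange energy through quartets, on the time scale $\epsilon^{-2}$. Zakharov [23] derived a cubic equation for this exchange, and Krasitskii [15] obtained its Hamiltonian form. Unlike envelope equations, it does not require a narrow spectrum. It is the usual starting point for deriving the nonlinear Schrödinger, Dysthe and Hasselmann equations, and it is also integrated numerically [4]; see [19] for a review. Its derivation is formal. To our knowledge, it has remained unknown whether its Cauchy problem is well-posed, and whether its solutions approximate water waves.

The available theorems concern neighboring questions. For a single narrow wave packet, the nonlinear Schrödinger approximation was justified by Totz and Wu [21] and, in three dimensions, by Totz [20]. For one-dimensional periodic surfaces, Berti, Feola and Pusateri [6] made the quartic normal form rigorous. Well-posedness of the kinetic equation, which involves only resonant quartets, is due to Pan and Wu [18] and to Deng, Ionescu and Pusateri [9].

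A first obstacle to a general justification is the existence of the water waves themselves. The long-time results [12, 22, 24] require a small $L^2$-based norm, which a sea of given steepness does not have on a large domain. For such a sea on a torus of size $R$, the lifespan in [24] is of order $\epsilon^{-2}/(R\log^2R)$. For non-decaying data there is a local theory [1, 13], and the analytic theory of [2] reaches times of order $\epsilon^{-1}$.

In this work we answer both questions. *The Zakharov equation is ill-posed, but it becomes well-posed and accurate once some non-resonant quartets are removed.*

### 1.2. The equations and their restriction

Let $\zeta$ be the surface elevation and $\psi$ the trace of the velocity potential. They solve the water waves system (WW) recalled in Appendix A, with gravity equal to one. We set
$$\omega(k)=|k|^{1/2},\qquad \omega=|D|^{1/2},\qquad u=\zeta+i\omega\psi .$$
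A *mode* is a pair $\kappa=(k,\Omega)$ with $k\in\mathbb R^2\setminus\{0\}$ and $\Omega=\pm\omega(k)$. We write $-\kappa=(-k,-\Omega)$ and $\omega_j=\omega(k_j)$, and $\theta_{ij}$ is the angle between $k_i$ and $k_j$. For three or four modes whose wave vectors sum to zero, let
$$h_3=\sum_{i<j}\Omega_i\Omega_j(1+\cos\theta_{ij}),\qquad 
h_4=\sum_{i<j}\Omega_i\Omega_j\big(|k_i|+|k_j|-|k_i+k_l|-|k_i+k_n|\big),$$
where $l,n$ are the two remaining indices. Define
$$W=h_4+J_{12|34}+J_{13|24}+J_{14|23},\tag{1.1}$$
$$J_{12|34}=\frac14\sum_{\kappa}\Omega\,h_3(\kappa,\kappa_1,\kappa_2)\,h_3(-\kappa,\kappa_3,\kappa_4)\Big(\frac1{\Omega_3+\Omega_4-\Omega}-\frac1{\Omega_1+\Omega_2+\Omega}\Big).$$
The sum runs over the two modes $\kappa=(k_3+k_4,\Omega)$, and is empty if $k_3+k_4=0$. The function $W$ is real and symmetric. It is unchanged if all the $k_j$, or all the $\Omega_j$, change sign.

The Zakharov equation is
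$$\partial_ty+i\omega y=Z(y),\qquad \widehat{Z(y)}(k_0)=-i\omega_0\int_{k_0+k_1=k_2+k_3}T\ \overline{\hat y(k_1)}\,\hat y(k_2)\,\hat y(k_3),\tag{Z}$$
where $T=\frac1{16}W(-\kappa_0,-\kappa_1,\kappa_2,\kappa_3)$ and $\kappa_j=(k_j,\omega_j)$. In the customary variable $\hat y/\sqrt{2\omega}$ the kernel is $2(\omega_0\omega_1\omega_2\omega_3)^{1/2}T$. This is Krasitskii's kernel [15], as displayed for instance in [14], and it equals $|k|^3$ when all $k_j=k$.

Given $1<M<\infty$, the *restricted* equation is
$$\partial_ty+i\omega y=Z_M(y).\tag{Z$_M$}$$
It is obtained by replacing $T$ with
$$T_M=T\ \text{ if }\ \frac1M\le\frac{\omega_0+\omega_1}{\omega_2+\omega_3}\le M,\qquad T_M=0\ \text{ otherwise}.$$
This kernel has the symmetries and homogeneity of $T$, and agrees with $T$ near all resonances. We also consider the Galerkin truncation
$$\partial_ty+i\omega y=P_\Lambda Z(y),\qquad y=P_\Lambda y,\qquad P_\Lambda=\mathbf 1_{|D|\le\Lambda}.\tag{Z$^\Lambda$}$$

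### 1.3. Description of the results and recommendations

Our first result is generic non-existence for (Z) in Sobolev spaces. The quartets responsible have two long waves on one side and two short, nearly opposite waves on the other. They give a cubic term of order $3/2$, which dominates the dispersion at wavenumbers $|k|\gg\epsilon^{-2}$. All other quartets give terms of order at most one, and for this reason (Z$_M$) is well-posed.

We then prove that water waves with analytic data of size $\epsilon$ exist for times of order $\epsilon^{-2}$, whatever their spectrum. On this interval they stay within $O(\epsilon^2)$ of the solution of (Z$_M$). The same holds for (Z$^\Lambda$) when $|\log\epsilon|^2\le\Lambda\le\epsilon^{-4/3}$.

In computations, one should therefore not let $\Lambda\to\infty$ at fixed steepness in (Z$^\Lambda$). One should either keep $\Lambda$ in this range or use $T_M$. Discarding far-from-resonant quartets is a known way to reduce the cost of simulations [4], and our results show that it also cures the equation.

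### 1.4. Discussion and prospects

**The instability mechanism.** The plane wave $ae^{i(k_0\cdot x-\nu t)}$ solves (Z) for a suitable $\nu$. The linearized equation splits into $2\times2$ systems for the wave vectors $k_0\pm k$. By Lemma 3.2 below, their growth rates are
$$\tfrac18|a|^2|k_0|\,|k|^{3/2}\sin^2\theta+O(|k|)\qquad(|k|\to\infty),$$
where $\theta$ is the angle between $k$ and $k_0$. The linearized problem is thus ill-posed even for analytic data. The leading term vanishes for collinear waves, so one-dimensional studies do not see it.

**Truncated models.** Ambrose, Bona and Nicholls [3] gave evidence that truncations of the Craig–Sulem expansion are ill-posed. Duchêne and Melinand [10] traced the instability of the quadratic truncation to the operator $B|D|B$, where $B$ is the vertical velocity. They found that it acts at wavenumbers above $\epsilon^{-2}$, and restored well-posedness by inserting a Fourier multiplier in the Hamiltonian. The same operator enters $h_4$, and the same threshold appears here.

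**Ideas taken from earlier work.** The coordinates of Section 5, in which the tangential velocity is quadratic, are related to those of Creamer, Henyey, Schult and Wright [8] and of Wu [22]. Normal forms limited to wavenumbers below a threshold depending on $\epsilon$ appear in [5]. The space-time norms come from Duchon and Robert [11]. The non-existence argument is of Lax–Mizohata type; see [16].

**Limitations.** The estimates that are uniform in the spectrum require analytic data, and hold up to time $T_0\epsilon^{-2}$ for a small constant $T_0$. For Sobolev data we prove convergence on a fixed torus, assuming bounds on the solutions (Proposition 2.6). We do not treat finite depth, and we do not claim that the exponent $4/3$ is optimal.

### 1.5. Outline

Section 2 states the results. Section 3 contains the kernel estimates and a fixed point lemma. Section 4 proves consistency and convergence, and Section 5 proves the large-time existence of water waves. Section 6 treats Sobolev spaces. Appendix A constructs the harmonic extension.

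## 2. Main results

We use the following notations.

- $\Gamma$ is either $\mathbb R^2$ with Lebesgue measure, or a countable subgroup of $\mathbb R^2$ with counting measure. Functions are written $f(x)=\int_\Gamma\hat f(k)e^{ik\cdot x}dk$. A *lattice* is a discrete subgroup of rank two, and corresponds to periodic functions.
- $\Pi$ removes the zero Fourier mode; it is the identity if $\Gamma=\mathbb R^2$. The unknowns $u$ and $y$ have no zero mode.
- $\langle k\rangle=1+|k|$, and $\mathcal R=\nabla|D|^{-1}$, with symbol $0$ at $k=0$.
- For $s,\rho\ge0$, $A^s_\rho$ is the Banach algebra with norm $\int_\Gamma\langle k\rangle^se^{\rho|k|}|\hat f|\,dk$. Indices equal to zero are omitted.
- If $\Gamma$ is $\mathbb R^2$ or a lattice, $\|f\|_{H^s}=\|\langle k\rangle^s\hat f\|_{L^2(\Gamma)}$. Then $H^s\subset A^\sigma$ for $s>\sigma+1$.
- A map is *analytic* if it is the sum of a normally convergent series of multilinear maps on a ball centered at zero.

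**Theorem 2.1 (Ill-posedness).** *Let $\Gamma$ be $\mathbb R^2$ or a lattice, and $s>3$. The set of data $y_0\in H^s$ for which (Z) has a solution in $L^\infty(0,\tau;H^s)$, for some $\tau>0$, is meagre in $H^s$.*

In particular, the data without a solution are dense, and some are arbitrarily small.

**Theorem 2.2 (Well-posedness).** *Let $\Gamma$ be $\mathbb R^2$ or a lattice, $s>7/2$ and $1<M<\infty$. There exists $T_0>0$ such that, for any $\epsilon>0$ and $\|y_0\|_{H^s}\le\epsilon$, equation (Z$_M$) has a unique solution $y\in C([0,T_0\epsilon^{-2}];H^s)$ with data $y_0$. It satisfies $\|y\|_{H^s}\le2\epsilon$. On this ball of data, the solution map is Lipschitz for the $L^2$ norm.*

In the next three theorems $\Gamma$ is arbitrary, and *no constant depends on $\Gamma$*.

**Theorem 2.3 (Large-time existence).** *Let $0<\rho\le1$. There exist $\epsilon_0,T_0,C>0$ such that, if $\|u_0\|_{A_\rho}\le\epsilon\le\epsilon_0$, then (WW) has a unique solution $u\in C([0,T_0\epsilon^{-2}];A^6_{\rho/16})$ with data $u_0$ satisfying*
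$$\|u(t)\|_{A^6_{\rho/16}}\le C\epsilon .$$

**Theorem 2.4 (Consistency).** *Let $1<M<\infty$. There exist a polynomial map $\mathcal N$ of degree three and $\delta,C>0$ such that the following holds for all $r\ge0$. If $u$ is a solution of (WW), continuous in $A^6_r$, with $\|u\|_{A^6_r}\le\delta$, then*
$$\|\mathcal N(u)-u\|_{A^4_r}\le C\|u\|^2_{A^6_r},\qquad 
\big\|(\partial_t+i\omega)\mathcal N(u)-Z_M(\mathcal N(u))\big\|_{A^2_r}\le C\|u\|_{A^6_r}^4 .$$

**Theorem 2.5 (Convergence).** *Let $0<\rho\le1$ and $1<M<\infty$. There exist $\epsilon_0,T_0,C>0$ such that the following holds. Let $\|u_0\|_{A_\rho}\le\epsilon\le\epsilon_0$ and $|\log\epsilon|^2\le\Lambda\le\epsilon^{-4/3}$. Then there exist on $[0,T_0\epsilon^{-2}]$*

- *the solution $u$ of (WW) with data $u_0$;*
- *solutions $y$ and $y^\sharp$ of (Z$_M$) with data $u_0$ and $\mathcal N(u_0)$;*
- *the solution $y^\Lambda$ of (Z$^\Lambda$) with data $P_\Lambda u_0$.*

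*In the norm of $A_{\rho/32}$, and hence uniformly in space, they satisfy*
$$\|u(t)-y(t)\|+\|u(t)-y^\Lambda(t)\|\le C\epsilon^2,\qquad \|\mathcal N(u(t))-y^\sharp(t)\|\le C\epsilon^4t .$$

The data may be any finite sum of plane waves of amplitude $O(\epsilon)$, with no arithmetic condition on the wave vectors. They may also be sums of analytic wave packets of arbitrarily large width.

**Proposition 2.6 (Sobolev data).** *Let $\Gamma$ be a lattice, $1<M<\infty$ and $L,T_0>0$. There exist $\epsilon_0,C>0$ such that the following holds for $\epsilon\le\epsilon_0$. Let $u$ solve (WW) and $y$ solve (Z$_M$) on $[0,T_0\epsilon^{-2}]$, with $u(0)=y(0)$ and $\|u\|_{H^8}+\|y\|_{H^4}\le L\epsilon$. Then $\|u-y\|_{L^2}\le C\epsilon^2$.*

Bounds of this type on $u$ are the object of the quartic energy inequality of [24], which we do not use.

## 3. Technical ingredients

### 3.1. Estimates on the kernel

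We will use the elementary inequality
$$a+b-\sqrt{a^2+b^2}\ge b/2\qquad(a\ge b\ge0).\tag{3.1}$$

**Lemma 3.1.** *If $k_1+k_2+k_3=0$ and $|k_1|\ge|k_2|\ge|k_3|>0$, then*
$$|\Omega_1+\Omega_2+\Omega_3|\ge\omega_3/2,\qquad |h_3|\le5\,\omega_1\omega_3 .$$

*Proof.* The first bound follows from (3.1) and $\omega_1^2\le\omega_2^2+\omega_3^2$. For the second, use
$$1+\cos\theta_{12}=\frac{|k_3|^2-(|k_1|-|k_2|)^2}{2|k_1||k_2|}\le\frac{|k_3|^2}{2|k_1||k_2|}.\qquad\square$$

Individual terms of $W$ can grow like the power $3/2$ of the largest wavenumber. The next lemma identifies what survives.

**Lemma 3.2.** *Assume $|k_1|,|k_2|\ge m:=\max(|k_3|,|k_4|)$, and let $K=|k_1|$. Then*
$$W=-\mathbf 1_{\Omega_1\Omega_2>0}\,K\,\Omega_3\Omega_4\big(\sin^2\theta_{13}+\sin^2\theta_{14}\big)+O(K^{1/2}m^{3/2}).$$

*Proof.* Lemma 3.1 gives $|W|\lesssim K^2$, so we may assume $m\le K/100$. By symmetry we take $\Omega_1>0$. Let $\nu$ be the sign of $\Omega_2$, and $c_j=\cos\theta_{1j}$. The symbol $\simeq$ denotes equality up to $O(K^{1/2}m^{3/2})$.

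In $h_4$, the pair $\{1,2\}$ contributes $\Omega_1\Omega_2$ times the second difference
$$|k_1|+|k_1+k_3+k_4|-|k_1+k_3|-|k_1+k_4|=O(m^2/K).$$
Each mixed pair contributes $O(K^{1/2}m^{3/2})$. The remaining pair $\{3,4\}$ gives
$$h_4\simeq-2K\Omega_3\Omega_4.\tag{3.2}$$
In $J_{12|34}$ we have $|\Omega|\lesssim m^{1/2}$. By Lemma 3.1 the two factors $h_3$ are $O(K^{1/2}m^{1/2})$ and $O(m)$. After division by their own denominators they are $O(K^{1/2})$ and $O(m^{1/2})$. Hence $J_{12|34}\simeq0$.

For the other two terms, consider a triad $k'+k''+k_j=0$ with $j\in\{3,4\}$ and $k'=\varrho k_1+O(m)$, $\varrho=\pm1$. Let $\sigma',\sigma''$ be the signs of $\Omega',\Omega''$. We claim that
$$h_3=K^{1/2}\Omega_j\big(\gamma+O(m/K)\big),\qquad \frac1{\Omega'+\Omega''+\Omega_j}=d+O(m^{1/2}/K),\tag{3.3}$$
where
$$(\gamma,d)=\begin{cases}\Big(2\sigma',\ \dfrac{\sigma'}{2K^{1/2}}\Big)&\text{if }\sigma''=\sigma',\\[2ex] \Big(2\sigma'\varrho c_j,\ \dfrac1{\Omega_j}+\dfrac{\sigma'\varrho c_j}{2K^{1/2}}\Big)&\text{if }\sigma''=-\sigma'.\end{cases}$$
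Indeed, the pair $\{k',k''\}$ contributes $O(|k_j|^2/K)$ to $h_3$, and the other two pairs give the first formula. The second formula is clear if $\sigma''=\sigma'$. Otherwise, Taylor's formula for $\omega$ gives
$$\Omega'+\Omega''=-\frac{\sigma'\varrho c_j\,\Omega_j^2}{2K^{1/2}}+O(\Omega_j^2mK^{-3/2}),$$
and we expand the reciprocal around $1/\Omega_j$.

Let $\sigma$ be the sign of the internal frequency in $J_{13|24}$. Denote by $(\gamma,d)$ the values for the triad containing $\kappa_1,\kappa_3$, for which $(\sigma',\sigma'',\varrho)=(1,\sigma,1)$. Denote by $(\gamma',d')$ those for the triad containing $\kappa_2,\kappa_4$, for which $(\sigma',\sigma'',\varrho)=(\nu,-\sigma,-1)$. Since $|d|\lesssim1/\omega_3$ and $|d'|\lesssim1/\omega_4$, (3.3) yields
$$J_{13|24}\simeq K^{3/2}\Omega_3\Omega_4\,\Sigma,\qquad \Sigma=\frac14\sum_{\sigma=\pm1}\sigma\gamma\gamma'(d'-d).$$
Inserting the values above, we find
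$$\Sigma=\frac1{K^{1/2}}-c_3c_4\Big(\frac1{\Omega_4}-\frac1{\Omega_3}+\frac{c_4-c_3}{2K^{1/2}}\Big)\quad\text{if }\nu=-1,$$
$$\Sigma=\frac{c_3}{\Omega_3}-\frac{c_4}{\Omega_4}+\frac{c_3^2+c_4^2+c_4-c_3}{2K^{1/2}}\quad\text{if }\nu=1.$$
The term $J_{14|23}$ is obtained by exchanging the indices $3$ and $4$, so the antisymmetric parts cancel. Up to the same error, $J_{13|24}+J_{14|23}$ equals $2K\Omega_3\Omega_4$ if $\nu=-1$, and $K\Omega_3\Omega_4(c_3^2+c_4^2)$ if $\nu=1$. Adding (3.2) completes the proof. $\square$

Let $W_M$ be equal to $W$ when two frequencies are positive, two are negative, and the ratio of the moduli of their sums lies in $[1/M,M]$. Let $W_M=0$ otherwise. Thus $T_M$ is obtained from $W_M$ as $T$ is from $W$.

**Corollary 3.3.** *Let $K$ and $m$ be the largest and third largest wavenumbers of a quartet. With constants depending only on $M$,*
$$|W|\lesssim Km,\qquad |W_M|\lesssim K^{1/2}m^{3/2},\qquad |W-W_M|\lesssim K^{3/2}\,|\Omega_1+\Omega_2+\Omega_3+\Omega_4|.$$

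*Proof.* The first bound follows from Lemma 3.2. So does the second: if the two shortest waves have frequencies of the same sign and $W_M\ne0$, then $K\le4M^2m$.

For the third, it suffices to show $|\sum\Omega_j|\gtrsim m^{1/2}$ when $W_M\neq W$. If there are two frequencies of each sign, then
$$\Big|\sum\Omega_j\Big|\ge(1-1/M)K^{1/2}.\tag{3.4}$$
The case of four equal signs is clear. Suppose three frequencies have the same sign and moduli $a\ge b\ge c$. The fourth has modulus at most $\sqrt{a^2+b^2}+c$. So (3.1) gives $|\sum\Omega_j|\ge b/2\ge m^{1/2}/2$. $\square$

In a cubic term, let $n_1\ge n_2\ge n_3$ be the three input wavenumbers. Then $K\le3n_1$ and $m\le n_2$, so that
$$|\omega_0T|\lesssim n_1^{3/2}n_2,\qquad |\omega_0T_M|\lesssim n_1n_2^{3/2}.\tag{3.5}$$

### 3.2. A Cauchy–Kovalevskaya lemma

Given $\tau>0$ and $0<\rho\le1$, set $\rho(t)=\rho(1-\frac t{2\tau})$. Let $\mathcal X^s_\rho$ be the space of functions whose Fourier coefficients are continuous on $[0,\tau]$, with norm
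$$\|f\|_{\mathcal X^s_\rho}=\int_\Gamma\langle k\rangle^s\sup_{0\le t\le\tau}e^{\rho(t)|k|}|\hat f(t,k)|\,dk .$$
For $s\ge0$ it is a Banach algebra, contained in $C([0,\tau];A^s_{\rho/2})$. From now on, $E^s$ stands for either $A^s_\rho$ or $\mathcal X^s_\rho$.

Multilinear Fourier multipliers are estimated in $E^s$ by the modulus of their symbols, since the weights are submultiplicative. For instance, (3.5) shows that $Z:E^2\to E^{1/2}$, and that $Z_M:E^{s+1}\to E^s$ for $s\ge1$.

**Lemma 3.4.** *Let $\mathcal S,\mathcal C$ be maps acting at fixed time and vanishing at $0$. Assume that on the ball of radius $4R$ of $E^2$, for both choices of $E$,*

- *$\mathcal S$ is $\frac14$-Lipschitz into $E^2$;*
- *$\mathcal C$ is $\frac{\rho}{12\tau}$-Lipschitz into $E^1$.*

*If $\|w_0\|_{A^2_\rho}\le R$, then the problem*
$$(\partial_t+i\omega)(w+\mathcal S(w))=\mathcal C(w),\qquad w(0)=w_0,$$
*has a unique solution in that ball of $\mathcal X^2_\rho$. If $\mathcal S=0$ and $\tilde w$ in the same ball solves the equation with an additional source $g$, then*
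$$\|w-\tilde w\|_{\mathcal X^2_\rho}\le2\|w_0-\tilde w(0)\|_{A^2_\rho}+2\int_0^\tau\|g\|_{A^2_\rho}\,dt.\tag{3.6}$$

*Proof.* Let $If(t)=\int_0^te^{-i(t-t')\omega}f(t')\,dt'$. Since
$$\int_0^te^{(\rho(t)-\rho(t'))|k|}dt'\le\min\Big(\tau,\frac{2\tau}{\rho|k|}\Big)\le\frac{3\tau}{\rho\langle k\rangle},$$
we have $\|If\|_{\mathcal X^2_\rho}\le\frac{3\tau}\rho\|f\|_{\mathcal X^1_\rho}$. We also have
$$\|If\|_{\mathcal X^2_\rho}\le\int_0^\tau\|f\|_{A^2_\rho}\,dt.\tag{3.7}$$
The map $w\mapsto e^{-it\omega}(w_0+\mathcal S(w_0))-\mathcal S(w)+I\mathcal C(w)$ is therefore a $\frac12$-contraction of the ball. Its fixed point has initial value $w_0$, because $\mathrm{Id}+\mathcal S$ is injective. Estimate (3.6) follows by subtracting the two Duhamel formulas. $\square$

## 4. Full justification; proof of Theorems 2.4 and 2.5

*Proof of Theorem 2.4.* The system (WW) is Hamiltonian, with $H=\frac12\int\zeta^2+\psi G(\zeta)\psi$; see [23, 7]. The cubic and quartic parts of $H$ are
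$$H_3=\frac12\int\zeta\big(|\nabla\psi|^2-(|D|\psi)^2\big),\qquad 
H_4=\frac12\int\zeta|D|\psi\,\big(|D|(\zeta|D|\psi)-\zeta|D|^2\psi\big).$$
We use this only as an identity between the symbols of the Taylor expansion of (WW). The formal computation below likewise produces identities between symbols. Each involves finitely many modes and does not depend on $\Gamma$.

Set $u_{(k,\omega(k))}=\frac12\hat u(k)$ and $u_{(k,-\omega(k))}=\frac12\hat{\bar u}(k)$. Then $\hat\zeta(k)=\sum_\pm u_\kappa$ and $\hat\psi(k)=\sum_\pm u_\kappa/(i\Omega)$. After symmetrization,
$$H_2=\sum u_\kappa u_{-\kappa},\qquad H_n=\frac1{n!}\sum h_n\,u_{\kappa_1}\cdots u_{\kappa_n}\quad(n=3,4),$$
where the sums are over modes with zero total wave vector. The equations read $\dot u_\kappa=\{u_\kappa,H\}$, with
$$\{F,G\}=-\frac i2\sum_\kappa\Omega\,\frac{\partial F}{\partial u_\kappa}\frac{\partial G}{\partial u_{-\kappa}} .$$
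The operator $\{H_2,\cdot\}$ multiplies a symbol by $i\sum\Omega_j$.

Let $F_3$ be the cubic form with symbol $ih_3/\sum\Omega_j$, normalized like $H_3$. Then $\{H_2,F_3\}=-H_3$, and
$$\tfrac12\{H_3,F_3\}=\frac1{16}\sum\Omega\,\frac{h_3(\kappa,\kappa_1,\kappa_2)\,h_3(-\kappa,\kappa_3,\kappa_4)}{\Omega_3+\Omega_4-\Omega}\,u_{\kappa_1}u_{\kappa_2}u_{\kappa_3}u_{\kappa_4}.$$
Symmetrizing over the six ordered pairings shows that $H_4+\frac12\{H_3,F_3\}$ has symbol $W$.

Let $F_4$ be the quartic form with symbol $i(W-W_M)/\sum\Omega_j$, and let $L_n=\{\cdot,F_n\}$. Then
$$e^{L_4}e^{L_3}H=H_2+\frac1{24}\sum W_M\,u_{\kappa_1}u_{\kappa_2}u_{\kappa_3}u_{\kappa_4}+\text{terms of degree}\ge5 .$$
The Hamiltonian equation of the first two terms is (Z$_M$). The factor $1/16$ in $T_M$ comes from the coefficient $\frac12\cdot\frac36$ and the normalization $u_\kappa=\frac12\hat u$.

The formal map $e^{-L_3}e^{-L_4}$ preserves products and Poisson brackets. Hence the series $e^{-L_3}e^{-L_4}u$ solves (Z$_M$) up to terms of degree four. We define $\mathcal N$ as its truncation,
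$$\mathcal N(u)=u-L_3u+\tfrac12L_3^2u-L_4u .$$
By Lemma 3.1, $L_3u$ has symbol $O(K)$, where $K$ is the largest wavenumber involved. By Corollary 3.3, $L_4u$ has symbol $O(K^2)$. Thus $\mathcal N-\mathrm{Id}$ loses at most two derivatives, which proves the first estimate.

By Appendix A, the right-hand side of (WW) is analytic from $A^{s+3/2}_r$ to $A^s_r$. Substituting it for $\partial_tu$ makes the residual an analytic function of $u\in A^6_r$ with values in $A^2_r$. Its terms of degree at most three vanish, and the second estimate follows. $\square$

*Proof of Theorem 2.5, assuming Theorem 2.3.* Let $r=\rho/16$ and $\tau\le T_0\epsilon^{-2}$. On a ball of radius $O(\epsilon)$, the map $Z_M:E^2\to E^1$ is $O(\epsilon^2)$-Lipschitz. For small $T_0$, Lemma 3.4 with $\mathcal S=0$ provides $y$ and $y^\sharp$ in $\mathcal X^2_r$.

By Theorems 2.3 and 2.4, $\mathcal N(u)$ is $O(\epsilon)$ in $A^3_r$ and solves (Z$_M$) with a source $O(\epsilon^4)$ in $A^2_r$. By (3.7) it is $O(\epsilon)$ in $\mathcal X^2_r$. Reducing $T_0$, we may apply (3.6). Taking $\tau=t$ gives the estimate for $y^\sharp$. Since $\mathcal N(u)-u=O(\epsilon^2)$ at all times, it also gives the estimate for $y$.

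We turn to $y^\Lambda$. Let $S$ be the cubic operator of the same form as $Z$ with symbol
$$\frac{\omega_0(T-T_M)}{\omega_0+\omega_1-\omega_2-\omega_3}.$$
By (3.4) and Corollary 3.3 this symbol is $O(n_1n_2)$, so $S$ loses one derivative. On the range of $P_\Lambda$, set
$$\mathcal S(f)=P_\Lambda S(f),\qquad \mathcal C(f)=P_\Lambda Z_M(f)+d\mathcal S(f)P_\Lambda Z(f).$$
On a ball of radius $O(\epsilon)$ of $E^2$, the map $\mathcal S$ is $O(\Lambda\epsilon^2)$-Lipschitz into $E^2$. Since $\mathrm{Id}+d\mathcal S$ is then invertible, (Z$^\Lambda$) is equivalent to
$$(\partial_t+i\omega)(f+\mathcal S(f))=\mathcal C(f).$$
The map $\mathcal C$ is $O(\epsilon^2+\Lambda^{3/2}\epsilon^4)$-Lipschitz into $E^1$, and $\Lambda^{3/2}\le\epsilon^{-2}$. Lemma 3.4 therefore gives $y^\Lambda=O(\epsilon)$ in $\mathcal X^2_{\rho/2}$.

In particular $y^\Lambda$ is $O(\epsilon)$ in $A^s_{\rho/8}$ for every $s$, uniformly in $\Lambda$. Hence $\tilde y=y^\Lambda+\mathcal S(y^\Lambda)$ solves (Z$_M$) with a source of size $O(\epsilon^5+\epsilon^3e^{-r\Lambda})$ in $A^2_r$. This is $O(\epsilon^5)$ because $\Lambda\ge|\log\epsilon|^2$. Similarly, $\tilde y-y^\Lambda$ and $\tilde y(0)-u_0$ are $O(\epsilon^3)$ in $A^2_r$. By (3.7) and (3.6), $y^\Lambda-y=O(\epsilon^3)$ in $A_{r/2}$. $\square$

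## 5. Large-time existence; proof of Theorem 2.3

Each normal form transformation costs derivatives, while Lemma 3.4 allows the loss of only one. We first choose coordinates in which the quadratic terms lose half a derivative. We then remove these terms only at wavenumbers below a multiple of $\epsilon^{-2}$.

### 5.1. A change of coordinates

We parametrize the surface by
$$X(t,\alpha)=(\alpha+\xi,\eta),\qquad \xi=\mathcal R\eta .$$
Let $v=(V,B)$ be the fluid velocity at the point $X$. Our unknown is
$$w=\omega\eta+i\beta,\qquad \beta=\Pi B .$$
Assume that $w$ is small in $E^2$. Then $\nabla\eta$ and $\nabla\xi$ are small in $E^{3/2}$. Let $\mathcal V=(\mathcal V_1,\mathcal V_2,\mathcal V_3)$ be the operator of Lemma A.1, which maps $|D|(\Phi\circ X)$ to $\nabla\Phi\circ X$ for harmonic $\Phi$.

The operator $\mathcal B=\Pi\mathcal V_3$ is close to the identity on $\Pi E^s$ for $s=\frac12,1,\frac32$. We define
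$$v=\mathcal V\mathcal B^{-1}\beta .$$
This is the trace of the gradient of a harmonic function $\Phi$, and $\Pi v_3=\beta$.

**Lemma 5.1.** *The map $w\mapsto v$ is analytic from $E^2$ to $E^2$, with linear part $(\mathcal R\beta,\beta)$.*

*Proof.* It is analytic into $E^{3/2}$ by Lemma A.1. We claim that
$$|D|v_j=\mathcal B^{-1}\Pi\mathcal V_j|D|\beta\qquad(j=1,2,3).$$
By density we may assume that $\eta$ is bounded. The bounded harmonic function $\partial_j\Phi$ has trace $v_j$, so $\mathcal V|D|v_j=\nabla\partial_j\Phi\circ X$. The symmetry of the Hessian gives $\mathcal V_3|D|v_j=\mathcal V_j|D|\beta$, which proves the claim. Its right-hand side is analytic into $E^1$. $\square$

Define the tangential velocity $b$ by
$$b+b\cdot\nabla\xi-\mathcal R(b\cdot\nabla\eta)=V-\mathcal R\beta.\tag{5.1}$$
By a Neumann series, $b\in E^{3/2}$ is analytic in $w$ and has no linear part. We consider the system
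$$\begin{cases}\partial_t\eta=B-b\cdot\nabla\eta,\\[1ex]
\partial_t\beta=\Pi\Big(v\cdot\mathcal V|D|\beta-\mathcal V_3|D|\big(\eta+\tfrac12|v|^2\big)-b\cdot\nabla\beta\Big).\end{cases}\tag{5.2}$$
Its right-hand side depends only on $w$. It is thus a closed equation for $w$, and $\eta$ is recovered by integrating the first line in time.

**Lemma 5.2.** *Let $w$ be a small solution of (5.2) in $C([0,\tau];A^2_r)\cap C^1([0,\tau];A^1_r)$ with $r>0$, and let $\eta(0)\in A$. Then $X$ and $\Phi$ satisfy the kinematic and Bernoulli conditions.*

*Proof.* By (5.1) and the first equation, $\partial_tX+b\cdot\nabla X=v$. This is the kinematic condition.

Let $q=(\partial_t\Phi+\frac12|\nabla\Phi|^2+z)\circ X$. The construction in Lemma A.1 is $C^1$ in time, and it also applies to each $\partial_j\Phi$. Hence $\partial_t\Phi$ is harmonic, with a bounded gradient that tends to zero at depth. Its trace $q-\eta-\frac12|v|^2$ equals $\partial_t(\Phi\circ X)-v\cdot\partial_tX$, so the gradient of this trace lies in $\Pi A$. The chain rule and the uniqueness in Lemma A.1 give
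$$(\partial_t+b\cdot\nabla)B=(\partial_z\partial_t\Phi+\nabla\Phi\cdot\nabla\partial_z\Phi)\circ X
=\mathcal V_3|D|\big(q-\eta-\tfrac12|v|^2\big)+v\cdot\mathcal V|D|\beta .$$
Comparing with (5.2), we obtain $\mathcal B|D|q=0$. So $q$ depends only on time, which is Bernoulli's condition. $\square$

We define the coefficients $w_\kappa$ as we did $u_\kappa$.

**Lemma 5.3.** *System (5.2) has the form*
$$\partial_tw+i\omega w=N_2(w,w)+N_3(w).\tag{5.3}$$
*Here $N_3:E^2\to E^1$ is analytic, with terms of degree at least three. Moreover $\widehat{N_2}(k)=i\int_{k_1+k_2=k}\sum_\pm n\,w_{\kappa_1}w_{\kappa_2}$ for $k\neq0$, with a symmetric symbol satisfying*
$$|n|\lesssim\omega_1\omega_2,\qquad |n|\lesssim(\omega_1+\omega_2)\,|\omega(k)-\Omega_1-\Omega_2|.\tag{5.4}$$

*Proof.* By Lemmas A.1 and 5.1, the right-hand side of the equation for $w$ is analytic from $E^2$ to $E^1$. The equation for $\omega\eta$ has no quadratic term. By (A.1), the quadratic term in the equation for $\beta$ is $\Pi$ applied to
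$$[|D|,\eta]|D|\eta+[|D|,\xi]\cdot\nabla\eta+\mathcal R\beta\cdot\nabla\beta+\beta|D|\beta-\tfrac12|D|\big(|\mathcal R\beta|^2+\beta^2\big).$$
Let $\sigma_j$ be the sign of $\Omega_j$. Using $\hat\eta=\sum_\pm w_\kappa/\omega(k)$ and $\hat\beta=-i\sum_\pm\sigma w_\kappa$, we find
$$n=\frac{1-\cos\theta_{12}}2\Big(\frac{|k_1|(|k|-|k_1|)+|k_2|(|k|-|k_2|)}{\omega_1\omega_2}-\sigma_1\sigma_2\big(|k_1|+|k_2|-|k|\big)\Big).$$
The first bound in (5.4) follows from the triangle inequality. If $|k|\ge\frac12\min(|k_1|,|k_2|)$, it implies the second by Lemma 3.1.

Otherwise $|k_1|$ and $|k_2|$ are comparable and larger than $|k|$. If $\sigma_1=\sigma_2$, the divisor is at least $\max(\omega_1,\omega_2)$, which suffices. If $\sigma_1=-\sigma_2$, the large bracket equals
$$|k|\Big(\frac{|k_1|+|k_2|}{\omega_1\omega_2}-1\Big)-\frac{(\omega_1-\omega_2)(\omega_1^3-\omega_2^3)}{\omega_1\omega_2}=O(|k|),$$
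while the divisor is at least $\omega(k)/2$. $\square$

### 5.2. A partial normal form

**Proposition 5.4.** *Let $0<r\le1$ and $C_0>0$. There exist $\epsilon_0,T_0>0$ such that, if $\epsilon\le\epsilon_0$, $w_0=\Pi w_0$ and $\|w_0\|_{A^2_r}\le C_0\epsilon$, then (5.3) has a solution on $[0,T_0\epsilon^{-2}]$ with data $w_0$ and $\|w\|_{\mathcal X^2_r}\le4C_0\epsilon$.*

*Proof.* Let $\delta>0$ be a small constant. Write $N_2=N_2^<+N_2^>$, according to whether $\omega_1+\omega_2\le\delta/\epsilon$ or not. Let $Q$ be the symmetric bilinear operator with symbol
$$-\frac{n}{\omega(k)-\Omega_1-\Omega_2}\,\mathbf 1_{\omega_1+\omega_2\le\delta/\epsilon}.$$
By (5.4), with constants independent of $\delta$ and $\epsilon$,
$$\begin{aligned}
\|Q(f,g)\|_{E^s}&\lesssim\frac\delta\epsilon\|f\|_{E^s}\|g\|_{E^s}\quad(s=1,2),&\qquad \|Q(f,g)\|_{E^1}&\lesssim\|f\|_{E^{3/2}}\|g\|_{E^{3/2}},\\
\|N_2^>(f,g)\|_{E^1}&\lesssim\frac\epsilon\delta\|f\|_{E^2}\|g\|_{E^2},& \|N_2(f,g)\|_{E^{3/2}}&\lesssim\|f\|_{E^2}\|g\|_{E^2}.
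\end{aligned}$$
For $N_2^>$ we used $|n|\lesssim\frac\epsilon\delta\,\omega_1\omega_2(\omega_1+\omega_2)$ on its support.

Set $\mathcal S(w)=Q(w,w)$ and
$$\mathcal C(w)=N_2^>(w,w)+N_3(w)+2Q\big(w,N_2(w,w)\big)+2Q\big(w,N_3(w)\big).$$
On the ball of radius $4C_0\epsilon$, the map $\mathcal S$ is $O(\delta)$-Lipschitz into $E^2$. The map $\mathcal C$ is $O(\epsilon^2/\delta)$-Lipschitz into $E^1$. Here we use the second bound on $Q$ for the third term, and the first bound for the last term. Choosing $\delta$ and then $T_0$ small, Lemma 3.4 provides a solution $w$ of $(\partial_t+i\omega)(w+\mathcal S(w))=\mathcal C(w)$.

Near each $w(t)$, the map $\mathrm{Id}+\mathcal S$ is a diffeomorphism of $A^1_{r/2}$, so $w$ is $C^1$ in that space. By the choice of $Q$, the defect $g=\partial_tw+i\omega w-N_2(w,w)-N_3(w)$ satisfies $g+2Q(w,g)=0$. Hence $g=0$. $\square$

### 5.3. Completion of the proof

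Expanding a composition in its Taylor series gives
$$\|f\circ(\mathrm{id}+\xi)\|_{A_r}\le\|f\|_{A_{r'}},\qquad r'=r+\|\xi\|_{A_r}.\tag{5.5}$$

*Initial data.* By (5.5), the map $\eta\mapsto\zeta_0\circ(\mathrm{id}+\mathcal R\eta)$ is a contraction of the ball of radius $\epsilon$ in $A_{3\rho/4}$. Let $\eta_0$ be its fixed point. Let $B_0$ be the initial vertical velocity in Eulerian coordinates, which is $O(\epsilon)$ in $A_{7\rho/8}$ by Lemma A.1. Set $\beta_0=\Pi(B_0\circ(\mathrm{id}+\mathcal R\eta_0))$. Then $w_0=O(\epsilon)$ in $A^2_{\rho/2}$, and by the uniqueness in Lemma A.1 it describes the given surface and velocity.

Proposition 5.4 and Lemma 5.2 now give a water wave on $[0,\tau]$, $\tau=T_0\epsilon^{-2}$, with $w(t)=O(\epsilon)$ in $A^2_{\rho/4}$.

*Return to Eulerian coordinates.* It remains to control the low wavenumbers of $\eta$. Let $[0,\tau']\subset[0,\tau]$ be the maximal interval on which $\|\eta\|_A\le\sqrt\epsilon$. On this interval $\eta$ and $\xi$ are $O(\sqrt\epsilon)$ in $A_{\rho/4}$, and their gradients are $O(\epsilon)$. Solving $\tilde\xi=-\xi\circ(\mathrm{id}+\tilde\xi)$ by contraction gives the inverse $\mathrm{id}+\tilde\xi$ of $\mathrm{id}+\xi$, with $\tilde\xi=O(\sqrt\epsilon)$ in $A_{\rho/8}$.

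The functions $\zeta=\eta\circ(\mathrm{id}+\tilde\xi)$ and $\psi=\Phi\circ X\circ(\mathrm{id}+\tilde\xi)$ solve (WW). By the chain rule and (5.5), $\nabla\zeta$ and $\nabla\psi$ are $O(\epsilon)$ in $A_{\rho/8}$. Integrating the equation for $\psi$ shows that $\omega\psi$ is continuous in $A$. Therefore
$$\|u\|_{A^6_{\rho/16}}\le C(\|u\|_A+\epsilon).\tag{5.6}$$
As long as $\|u\|_A\le3\epsilon$, Theorem 2.4 with $M=2$ gives
$$\|u(t)\|_A\le\|\mathcal N(u_0)\|_A+C\epsilon^2+C\epsilon^3t\le2\epsilon,$$
provided $\epsilon_0$ and $T_0$ are small. By continuity, $\|u\|_A\le2\epsilon$ on $[0,\tau']$. By (5.5) and (5.6), $\eta=\zeta\circ(\mathrm{id}+\xi)$ is then $O(\epsilon)$ in $A$. Hence $\tau'=\tau$, and (5.6) is the stated bound.

*Uniqueness.* In the unknowns $(\nabla\zeta,\nabla\psi)$, the right-hand side of (WW) is Lipschitz from a small ball of $A^1_r$ into $A_r$, uniformly in $r$. The abstract Cauchy–Kovalevskaya uniqueness theorem [17] then applies on successive short time intervals. $\square$

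## 6. Sobolev spaces; proof of Theorems 2.1 and 2.2

### 6.1. Ill-posedness

Fix a nonzero, real, even function $\varphi\in C_c^\infty(\mathbb R^2)$ supported in the unit ball, and let $e=(1,0)$. For large $\lambda$, set
$$\varphi_\lambda(k)=\lambda^{-1/2}\varphi\Big(\frac{k-\lambda e}{\sqrt\lambda}\Big),\qquad \ell_\lambda(f)=\int_\Gamma\varphi_\lambda\hat f .$$
Then $\|\varphi_\lambda\|_{L^2(\Gamma)}\approx1$ and $|\ell_\lambda(f)|\lesssim\lambda^{-s}\|f\|_{H^s}$. Let $\theta(k,k')$ denote the angle between two vectors, and define
$$p(y)=\Big(\int_\Gamma\omega(k)\hat y(k)\,dk\Big)\Big(\int_\Gamma\omega(k)\sin^2\theta(e,k)\,\hat y(k)\,dk\Big).$$
When $p(y)\neq0$, set
$$U_\lambda(y)=\ell_\lambda(y)+i\frac{p(y)}{|p(y)|}\,\ell_\lambda(\bar y).$$

**Proposition 6.1.** *Let $s>3$. If $y\in L^\infty(0,\tau;H^s)$ solves (Z) and $p(y_0)\ne0$, then $U_\lambda(y_0)=O(\lambda^{-s-1/2})$ as $\lambda\to\infty$.*

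*Proof.* Constants may depend on $y$. By (3.5), $y$ is Lipschitz in time with values in $H^{s-3/2}\subset A^{1/2}$. So $t\mapsto p(y(t))$ is Lipschitz.

*Step 1: the principal term.* For $\lambda/2\le|k|\le2\lambda$, we claim that
$$\partial_t\hat y(k)=\frac i8|k|^{3/2}\int_{|k_2|,|k_3|\le\lambda/1000}\omega_2\omega_3\sin^2\theta(k,k_2)\,\hat y(k_2)\hat y(k_3)\,\hat{\bar y}(k-k_2-k_3)+g(k),\tag{6.1}$$
where $g=O(\lambda^{1-s})$ in $L^2$ of this annulus.

In the region of integration, Lemma 3.2 gives
$$\omega_0T=-\tfrac1{16}|k|^{3/2}\omega_2\omega_3\big(\sin^2\theta(k,k_2)+\sin^2\theta(k,k_3)\big)+O(n_1n_2^{3/2}).$$
The two sines contribute equally, by symmetry. Outside this region we have $|\omega_0T|\lesssim n_1n_2^{3/2}$. This follows from (3.5) if $n_2\ge10^{-6}n_1$. If $n_2<10^{-6}n_1$, the largest input must be $k_2$ or $k_3$, and Lemma 3.2 applies with $\Omega_1\Omega_2<0$.

Since $n_1\gtrsim\lambda$, Young's inequality bounds all these remainders by $\lambda^{1-s}\|y\|_{H^s}\|y\|_{A^{3/2}}^2$. The linear term is $O(\lambda^{1/2-s})$. This proves (6.1).

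*Step 2: testing on wave packets.* We integrate (6.1) against $\varphi_\lambda$ and set $k=k'+q$, where $q=k_2+k_3$. We have $\|\varphi_\lambda(\cdot+q)-\varphi_\lambda\|_{L^2}\lesssim|q|\lambda^{-1/2}$, and $k=\lambda e+O(\sqrt\lambda)$ on the support of $\varphi_\lambda$. Therefore
$$\varphi_\lambda(k)|k|^{3/2}\sin^2\theta(k,k_2)=\lambda^{3/2}\sin^2\theta(e,k_2)\,\varphi_\lambda(k')+O_{L^2_{k'}}(\lambda\langle q\rangle),$$
with an error supported in $|k'|\ge\lambda/2$. Removing the restriction on $k_2,k_3$ changes the coefficient $p(y)$ by $O(\lambda^{-1})$, since $y\in A^{3/2}$. We obtain
$$\frac d{dt}\ell_\lambda(y)=\frac i8\lambda^{3/2}p(y)\,\ell_\lambda(\bar y)+O(\lambda^{1-s}).$$
Replacing $e$ by $-e$ leaves $p$ unchanged. Doing so and taking complex conjugates gives
$$\frac d{dt}\ell_\lambda(\bar y)=-\frac i8\lambda^{3/2}\,\overline{p(y)}\,\ell_\lambda(y)+O(\lambda^{1-s}).$$

*Step 3: the growing component.* Let $p_0=p(y_0)$ and $\mu=\frac18|p_0|\lambda^{3/2}$. The function $U(t)=\ell_\lambda(y(t))+i\frac{p_0}{|p_0|}\ell_\lambda(\bar y(t))$ satisfies
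$$U'=\mu U+O(\lambda^{1-s}+t\lambda^{3/2-s}),\qquad U=O(\lambda^{-s}).$$
Integrating backward from $\tau$, we find
$$|U(0)|\lesssim e^{-\mu\tau}\lambda^{-s}+\int_0^\tau e^{-\mu t}(\lambda^{1-s}+t\lambda^{3/2-s})\,dt\lesssim\lambda^{-s-1/2}.\qquad\square$$

*Proof of Theorem 2.1.* The set $\{p=0\}$ is a union of two closed hyperplanes, so it is nowhere dense. By Proposition 6.1, all other data with a solution belong to one of the sets
$$S_j=\big\{y_0:\ p(y_0)\neq0,\ \ |U_\lambda(y_0)|\le j\lambda^{-s-1/2}\ \text{ for all }\lambda\ge j\big\},\qquad j\in\mathbb N.$$
Each $S_j$ is relatively closed in $\{p\ne0\}$. We show that it has empty interior.

Given $y_0\in S_j$, let $\hat f_\lambda=\lambda^{-s-1/4}\varphi_\lambda$. Then $f_\lambda\to0$ in $H^s$, $\ell_\lambda(\bar f_\lambda)=0$, and $\ell_\lambda(f_\lambda)\approx\lambda^{-s-1/4}$. Moreover
$$|p(y_0+f_\lambda)-p(y_0)|\lesssim\|f_\lambda\|_{A^{1/2}}\lesssim\lambda^{3/4-s}.$$
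Hence
$$U_\lambda(y_0+f_\lambda)=\ell_\lambda(f_\lambda)+O(\lambda^{-s-1/2})+O(\lambda^{3/4-2s}),$$
and $y_0+f_\lambda\notin S_j$ for large $\lambda$. $\square$

### 6.2. Well-posedness of the restricted equation

We write $\langle f,g\rangle=\operatorname{Re}\int_\Gamma\hat f\,\overline{\hat g}$, and $y_j=\hat y(k_j)$.

**Lemma 6.2.** *For $s>7/2$ and smooth $y,y'$,*
$$|\langle Z_M(y),\langle D\rangle^{2s}y\rangle|\lesssim\|y\|^2_{A^{5/2}}\|y\|^2_{H^s},\tag{6.2}$$
$$|\langle Z_M(y)-Z_M(y'),y-y'\rangle|\lesssim\big(\|y\|^2_{A^{5/2}}+\|y'\|^2_{A^{5/2}}\big)\|y-y'\|_{L^2}^2.\tag{6.3}$$

*Proof.* Let $\mu_j=\omega_j\langle k_j\rangle^{2s}$. By the symmetries of $T_M$, the quantity in (6.2) equals
$$\tfrac14\operatorname{Im}\int(\mu_0+\mu_1-\mu_2-\mu_3)\,T_M\,\bar y_0\bar y_1y_2y_3 .$$
With $K$ and $m$ as in Corollary 3.3, the multiplier is $O(\langle K\rangle^{2s}m^{5/2})$. This is clear if $K\lesssim m$. If $K\gg m$ and $T_M\neq0$, the two largest wave vectors lie on opposite sides of the quartet and differ by at most $2m$. Then $\mu_0+\mu_1-\mu_2-\mu_3=O(\langle K\rangle^{2s}K^{-1/2}m)$, and Corollary 3.3 gives the claim. Young's inequality yields (6.2).

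For (6.3) it suffices to bound
$$\langle dZ_M(y)f,f\rangle=\operatorname{Im}\int\omega_0T_M\,\bar f_0\bar f_1y_2y_3+\operatorname{Im}\int(\omega_0-\omega_2)T_M\,\bar f_0\bar y_1f_2y_3,$$
where the second integral has been symmetrized. In the first, $|k_0|+|k_1|\lesssim|k_2|+|k_3|$ on the support of $T_M$, so the multiplier is $O((|k_2|+|k_3|)^{5/2})$.

In the second, let $n=|k_1|+|k_3|$. If $|k_0|\gg n$, then $|\omega_0-\omega_2|\lesssim n/\omega_0$ and $|T_M|\lesssim\omega_0n^{3/2}$. If $|k_0|\lesssim n$, all wavenumbers are $O(n)$. In both cases the multiplier is $O(n^{5/2})$, and Young's inequality concludes the proof. $\square$

*Proof of Theorem 2.2.* By (6.2) and $H^s\subset A^{5/2}$, the Galerkin approximations of (Z$_M$) satisfy $\frac d{dt}\|y\|^2_{H^s}\lesssim\|y\|^4_{H^s}$. They are therefore bounded by $2\epsilon$ on $[0,T_0\epsilon^{-2}]$.

By (3.5), $Z_M$ maps $H^s$ to $H^{s-1}$, so the truncation errors tend to zero in $L^2$. By (6.3) the approximations converge in $L^2$ to a solution, which is bounded and weakly continuous in $H^s$. The same inequality gives uniqueness and Lipschitz dependence.

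Finally, restarting the construction at any time $t_0$, in either direction, gives $\limsup_{t\to t_0}\|y(t)\|_{H^s}\le\|y(t_0)\|_{H^s}$. Hence $y$ is continuous in $H^s$. $\square$

*Proof of Proposition 2.6.* On a lattice, $H^8\subset A^6$, $H^4\subset A^{5/2}$ and $A\subset L^2$. By Theorem 2.4 with $r=0$, $\mathcal N(u)$ is $O(\epsilon)$ in $A^{5/2}$. It differs from $u$ by $O(\epsilon^2)$ in $L^2$, and solves (Z$_M$) up to $O(\epsilon^4)$ in $L^2$. We conclude by (6.3) and Gronwall's lemma. $\square$

## Appendix A. The water waves system

The fluid occupies the region $\{z<\zeta(t,x)\}$. Its potential $\Phi$ is harmonic, equals $\psi$ on the surface, and has a bounded gradient that tends to zero uniformly as $z\to-\infty$. Let $(V,B)$ be the value of $\nabla\Phi$ on the surface. The kinematic and Bernoulli conditions are
$$\begin{cases}\partial_t\zeta=G(\zeta)\psi:=B-V\cdot\nabla\zeta,\\ \partial_t\psi=-\zeta-\frac12(|V|^2+B^2)+B\,G(\zeta)\psi,\end{cases}\tag{WW}$$
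where $\psi$ is defined up to a function of time.

The next lemma treats any surface $X(\alpha)=(\alpha+\xi,\eta)$. We write $\mathsf d=(\xi,\eta)$.

**Lemma A.1.** *Let $s\ge0$, and let $\nabla\mathsf d$ be small in $E^s$, with no zero mode. There is a bounded operator $\mathcal V:\Pi E^s\to(E^s)^3$, analytic in $\nabla\mathsf d$ uniformly in $\Gamma$, $\rho$ and $\tau$, with the following properties.*

1. *Let $\mathsf d$ be bounded and $\nabla f\in\Pi E^s$. There is a harmonic function $\Phi$ below the surface with $\Phi\circ X=f$, whose gradient is bounded and tends to zero at depth. It satisfies $\nabla\Phi\circ X=\mathcal V|D|f$.*
2. *Any harmonic function with trace $f$ that has these properties, or is bounded, equals $\Phi$.*
3. *One has $\mathcal Vg=(\mathcal Rg,g)$ when $\mathsf d=0$, and*
$$\mathcal V_3g=g-[|D|,\eta]g-[|D|,\xi]\cdot\mathcal Rg+\text{terms of degree}\ge2\text{ in }\mathsf d.\tag{A.1}$$

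*Proof.* Let $\tilde E^s$ be the algebra of functions of $(\alpha,z)$, $z\le0$, whose Fourier coefficients are continuous and vanish as $z\to-\infty$. Its norm is that of $E^s$, with $\sup_z|\hat f(k,z)|$ in place of $|\hat f(k)|$.

Let $Y=(\alpha,z)+e^{z|D|}\mathsf d$. Then $\nabla Y-I$ is small in $\tilde E^s$, and $Y$ is a diffeomorphism onto the fluid domain. The matrix $\mathsf A=\det(\nabla Y)(\nabla Y)^{-1}(\nabla Y)^{-\top}$ is the identity plus a convergent power series in $\nabla Y-I$. A function $\Phi$ is harmonic if and only if $\mathbf U=\nabla(\Phi\circ Y)$ satisfies $\nabla\cdot(\mathsf A\mathbf U)=0$.

Let $\mathcal P\mathbf g=\nabla F$, where $\Delta F=\nabla\cdot\mathbf g$ in the half-space and $F=0$ on $\{z=0\}$. For $k\ne0$ the Green function is
$$\frac1{2|k|}\big(e^{|k|(z+z')}-e^{-|k||z-z'|}\big).$$
So $\mathcal P\mathbf g$ equals $(0,0,g_3)$ plus an integral operator in $z$ with kernel $O(|k|e^{-|k||z-z'|})$. For $k=0$ we set $\mathcal P\mathbf g=(0,0,g_3)$. Thus $\mathcal P$ is bounded on $\tilde E^s$. We define
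$$\mathbf U=\big(\mathrm{Id}+\mathcal P(\mathsf A-I)\big)^{-1}e^{z|D|}(\mathcal Rg,g),\qquad \mathcal Vg=\big((\nabla Y)^{-\top}\mathbf U\big)\big|_{z=0}.$$
The Neumann series gives the analyticity, and the choice $g=|D|f$ gives the first property.

The difference of two extensions as in the second property vanishes on the surface, is bounded at bounded depth, and is uniformly $o(|z|)$. Comparison with $\delta(C-z)$, for any $\delta>0$, shows that it is zero.

The terms of the series for $\mathcal V$ are multilinear Fourier multipliers whose symbols do not depend on $\Gamma$. As in [7], they are determined by taking $\Phi=e^{z|D|}\Phi_0$, with $\Phi_0$ a plane wave. To first order in $\mathsf d$,
$$\Phi\circ X=\Phi_0+\eta|D|\Phi_0+\xi\cdot\nabla\Phi_0,\qquad \partial_z\Phi\circ X=|D|\Phi_0+\eta|D|^2\Phi_0+\xi\cdot\nabla|D|\Phi_0 .$$
Eliminating $\Phi_0$ gives (A.1). $\square$

With $\mathsf d=(0,\zeta)$, the lemma shows that $(V,B)\in A^s_r$ is analytic in $(\nabla\zeta,\nabla\psi)\in A^s_r$, with the Taylor expansion of [7]. Hence (WW), written for $u$, has a right-hand side that is analytic from $A^{s+3/2}_r$ to $A^s_r$.

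Finally, $G(\zeta)\psi=(\mathsf A\mathbf U)_3|_{z=0}$ has no zero mode, by the definition of $\mathcal P$ at $k=0$. So the condition $u=\Pi u$ is preserved in time.
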